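\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\EQ}{\mathbb{E}_{Q}}
\newcommand{\tW}{\widetilde W}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\nT}[1]{\big\|#1\big\|_{(T)}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

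\title[Subcritical chaos for the zeta function]{Subcritical multiplicative chaos measures for the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $0<\beta<2$ and let $\tau$ be uniform on $[T,2T]$. We prove, unconditionally, that every limit point of the random measures $(\log T)^{-\beta^2/4}|\zeta(1/2+i\tau+ix)|^\beta dx$ is the multiplicative chaos measure of the random Euler product, multiplied by a density that lies between two positive constants. This is the subcritical conjecture of Saksman and Webb, except for the assertion that the density is constant. On mesoscopic intervals, sampled according to their contribution to the $\beta$th moment, the density disappears: at all but boundedly many dyadic scales, the normalized measure is close in law to an exact size-biased Gaussian multiplicative chaos.
\end{abstract}

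\maketitle

\section{Introduction}

The aim of this paper is to find multiplicative chaos measures in the Riemann $\zeta$ function itself, on the critical line and without any unproved hypothesis. Fyodorov, Hiary and Keating \cite{FHK,FK} predicted that, near a random point high on the line, $\log|\zeta|$ behaves like a log-correlated Gaussian field. The powers $|\zeta|^\beta$ should then behave like the multifractal measures that Kahane \cite{Kahane} built by exponentiating such fields.

Saksman and Webb \cite{SW16,SW20} proved this for the random model in which the phases $p^{-it}$ are independent. The resulting measure is non-trivial in the subcritical range $0<\beta<2$. They also proved that the random shifts of $\zeta$ converge to the random Euler product as generalized functions. That mode of convergence does not control $|\zeta|^\beta$, and they conjectured that $|\zeta|^\beta dx$, after normalization, converges to the chaos measure of the model. The analogue for random unitary matrices is known \cite{Webb,NSW}. For the critical exponent $\beta=2$, a proof by Harper, Saksman and Webb is announced in \cite{Atherfold}.

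For $0<\beta<2$ the known results concern orders of magnitude. Arguin, Ouimet and Radziwi\l\l\ \cite{AOR} showed that the integral of $|\zeta|^\beta$ over a typical unit interval is $(\log T)^{\beta^2/4+o(1)}$. Its mean has order $(\log T)^{\beta^2/4}$, by Heap, Radziwi\l\l\ and Soundararajan \cite{HRS} and Heap and Soundararajan \cite{HS}. See \cite{AB,AC} for the corresponding large deviation estimates and \cite{ABR} for the maximum. None of these results identifies a limiting measure. The obstacle, pointed out for instance in \cite{Vihko}, is that one cannot compute moments. To our knowledge an asymptotic formula for the mean of $|\zeta|^\beta$ is not known for any $0<\beta<2$, even on the Riemann hypothesis.

We show that the chaos can be identified in spite of this. We squeeze $|\zeta|^\beta$ between two expressions, each of which is a short Euler product times a trigonometric polynomial in the large primes. We then prove that \emph{any} such polynomial with divisor-bounded coefficients may be replaced by its mean in almost every short interval, as long as its length is slightly below $T^{1/2}$. Everything that we cannot compute is thereby confined to a bounded density. A bounded density can oscillate at only boundedly many scales, and this yields an exact limit theorem at the other scales.

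Several of our tools are borrowed. The truncated exponentials on blocks of primes, and the interpolation inequalities that go with them, come from \cite{Harper13,RS,HRS,HS}. Harper \cite{Harper19} factored the approximate functional equation into small and large primes and compared it with the random model. Truncated second moments are standard in the theory of chaos \cite{Berestycki}. The selection of good scales is an energy increment argument, in the spirit of \cite{Tao}, and magnifying intervals chosen according to their mass is an idea of Furstenberg \cite{Furstenberg}.

The next section states the results. In Section \ref{se:poly} we approximate Euler products by polynomials and prove the averaging estimate for the large primes. Sections \ref{se:macro} and \ref{se:meso} treat unit intervals and mesoscopic intervals. The construction of the two polynomials that squeeze $|\zeta|^\beta$ is left to the last section.

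\section{The measures and main results}

Let $\T^\infty$ be the group of sequences $\omega=(\omega(p))_p$ of unimodular numbers indexed by the primes. We write $\bP$ for its Haar measure and $\bE$ for the corresponding expectation. For real $t$ put $\theta_t=(p^{-it})_p\in\T^\infty$. Let $\tau$ be uniform on $[T,2T]$, with expectation $\E$. By the Kronecker--Weyl theorem, the law of $\theta_\tau$ tends to $\bP$ as $T\to\infty$.

\begin{definition}
Let $Z_u(\omega)=\prod_{\log p\le u}(1-\omega(p)p^{-1/2})^{-1}$. For $0<\beta<2$, define measures on $[0,1]$ by
\[
\mu_{\beta,u}(dx)=\frac{|Z_u(\theta_x\omega)|^\beta}{\bE|Z_u|^\beta}\,dx,
\qquad
\lambda_{\beta,T}(dx)=\frac{|\zeta(\frac12+i\tau+ix)|^\beta}{(\log T)^{\beta^2/4}}\,dx .
\]
\end{definition}

It is proved in \cite{SW20}, following \cite{SW16}, that $\mu_{\beta,u}$ converges weakly almost surely, as $u\to\infty$, to a measure $\mu_\beta=\mu_\beta(\omega)$. This limit is a subcritical Gaussian multiplicative chaos times a positive continuous function. In particular it is almost surely non-zero and has no atoms. The conjecture in \cite[Section 1]{SW20} is that $\lambda_{\beta,T}$ converges in law to a constant multiple of $\mu_\beta$. (There the shift is drawn from $[0,T]$; we work with dyadic ranges.) Our first result is the following.

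\begin{theorem}\label{th:main}
For every $\beta\in(0,2)$ there are constants $0<c_\beta<C_\beta<\infty$ with the following property. Along any sequence $T\to\infty$ the masses $\lambda_{\beta,T}[0,1]$ are uniformly integrable. Every limit point in law $(\omega,\lambda)$ of the pairs $(\theta_\tau,\lambda_{\beta,T})$ satisfies, almost surely,
\[
\lambda=f\,\mu_\beta(\omega)\qquad\text{with}\qquad c_\beta\le f\le C_\beta .
\]
\end{theorem}

The density $f$ may be random, but its bounds are not. So every limit point has the same null sets as a Gaussian multiplicative chaos, the same local dimension at every point, and the same multifractal spectrum. The proof also gives statements that involve no random model.

\begin{corollary}\label{co:short}
Let $0<\beta<2$. Let $y$ and $H$ tend to infinity with $T$, however slowly, with $\log y\le \log T/(\log\log T)^{20}$ and $H\le T$. Then, for all $t\in[T,2T]$ outside a set of measure $o(T)$,
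\begin{align*}
\int_t^{t+1}|\zeta(\tfrac12+is)|^\beta ds&\asymp_\beta\Big(\frac{\log T}{\log y}\Big)^{\beta^2/4}\int_t^{t+1}\prod_{p\le y}|1-p^{-1/2-is}|^{-\beta}ds,\\
\int_t^{t+H}|\zeta(\tfrac12+is)|^\beta ds&\asymp_\beta H(\log T)^{\beta^2/4}.
\end{align*}
\end{corollary}

Our second main result has no unknown density. For a measure $\alpha$ and an interval $I$, let $\alpha^I$ be the restriction of $\alpha$ to $I$, normalized to have mass one and transported affinely to $[0,1]$. Let $\mathcal P$ be the compact space of probability measures on $[0,1]$, with the Wasserstein $1$-distance, which we denote by $\dist$. For two laws on $\mathcal P$ we put $\dist(\Pi,\Pi')=\sup_F|\Pi(F)-\Pi'(F)|$, where $F$ ranges over the $1$-Lipschitz functions with $|F|\le1$. This metrizes convergence in law.

\begin{definition}\label{de:meso}
For an integer $j\ge0$, choose $t\in[T,2T]$ with probability density proportional to $\int_t^{t+2^{-j}}|\zeta(\frac12+is)|^\beta ds$. Let $\Pi_{\beta,T,j}$ be the law of the probability measure on $[0,1]$ that is proportional to
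\[
|\zeta(\tfrac12+it+i2^{-j}x)|^\beta\,dx .
\]
Let $G$ be the centred Gaussian field on $[-1,2]$ with covariance $\frac12\log(3/|x-y|)$, and let $\nu_\beta$ be the chaos measure formally given by $\exp(\beta G-\frac{\beta^2}{2}\Var G)dx$ on $[0,1]$. Define a law on $\mathcal P$ by
\[
\Pi_\beta(F)=\bE\big[\nu_\beta[0,1]\;F(\nu_\beta/\nu_\beta[0,1])\big].
\]
\end{definition}

Thus on both sides a configuration is weighted by its total mass and then normalized.

\begin{theorem}\label{th:meso}
For every $\beta\in(0,2)$ there is $\gamma>0$ with the following property. For each $\varepsilon>0$ there is $M=M(\beta,\varepsilon)$ such that, for all large $T$,
\[
\dist(\Pi_{\beta,T,j},\Pi_\beta)\le\varepsilon
\]
for all but at most $M$ of the integers $j\ge0$ with $2^j\le\log T/(\log\log T)^{\gamma}$.
\end{theorem}

The number of scales here grows like $\log\log T$, while $M$ does not depend on $T$. In particular, if $j$ is drawn uniformly from its range, then the normalized measure $|\zeta|^\beta dx$ converges in law to $\Pi_\beta$, with no passage to a subsequence.

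These results stop short of the full conjecture. We do not prove that $f$ is constant. By the uniform integrability in Theorem \ref{th:main}, the full conjecture implies an asymptotic formula for the $\beta$th moment of $\zeta$, so it cannot be proved without solving that problem. Remark \ref{re:missing} says which moment information would suffice. In Theorem \ref{th:meso} we cannot name the exceptional scales, and our proof needs the intervals to be weighted by their mass.

\section{A polynomial approximation for the field}\label{se:poly}

From now on $\beta\in(0,2)$ is fixed, $T$ is large, and
\[
k=\beta/2,\qquad L=\log T,\qquad n=\log L,\qquad U=L/n^{20},\qquad V=L/n^{10}.
\]
Implied constants and the positive constants $c,C$ may depend on $\beta$. We write $\|\cdot\|_q$ for the norm of $L^q(\bP)$.

Extend $\omega$ multiplicatively to the positive rationals. A \emph{polynomial} is a finite sum $F=\sum_r\widehat F(r)\omega(r)$. Its \emph{height} is the largest numerator or denominator of a rational $r$ that occurs. Height is submultiplicative. If only integers occur in $F$, then the height of $|F|^2$ is at most that of $F$. The \emph{spectral measure} of $F\in L^2(\bP)$ is $\varsigma_F=\sum_r|\widehat F(r)|^2\delta_{\log r}$. We put
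\[
F^x(\omega)=F(\theta_x\omega),\qquad A_\delta F=\frac1\delta\int_0^\delta F^x\,dx,
\]
and we regard $F$ also as a function of a real variable, $F(t)=F(\theta_t)$. Accordingly, $A_\delta F(t)$ is the average of $F$ over $[t,t+\delta]$ for any function $F$ on the line.

The probability density $\varphi(x)=2(x-\sin x)/(\pi x^3)$ has characteristic function $(1-|\xi|)_+^2$. It satisfies $\varphi(x)\asymp(1+x^2)^{-1}$ and $|\varphi'|\ll\varphi$. Let $\Phi(t)=T^{-1}\varphi(t/T)$ and $\E^*F=\int F(t)\Phi(t)dt$. Since $|\log(a/b)|\ge1/T$ for distinct positive integers $a,b\le T$,
\begin{equation}\label{eq:mean}
\E^*F^x=\bE F\qquad\text{for all $x$ and all polynomials $F$ of height at most $T$}.
\end{equation}
We shall also use the norm
\[
\nT{F}=\frac1T\int_{T/2}^{4T}|F(t)|\,dt\ll\E^*|F| .
\]

For $0\le u\le v$ with $v\ge1$, let
\[
Z_{u,v}[z]=\prod_{u<\log p\le v}(1-\omega(p)p^{-1/2-z})^{-1},\qquad Z_{u,v}=Z_{u,v}[0].
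\]
Here and below the index $u$ is omitted when it is $0$. For bounded real $a,a'$ and $|\Re z|\le\min(1/v,1/4)$, expanding each Euler factor to second order gives
\begin{equation}\label{eq:euler}
\begin{split}
\bE\,|Z_{u,v}|^a|Z_{u,v}[z]|^{a'}&\asymp\exp\Big(\sum_{u<\log p\le v}\frac{|a+a'p^{-z}|^2}{4p}\Big)\\
&\ll\Big(\frac v{\max(u,1)}\Big)^{(a+a')^2/4}(2+v|z|)^C .
\end{split}
\end{equation}
The last step uses Mertens' estimates and $|p^{-z}-1|\ll\min(1,|z|\log p)$. For $z=0$ the last bound is the true order of magnitude.

We now replace Euler products by polynomials. Let $E_d(x)=\sum_{r\le d}x^r/r!$. For even $d$ the derivative of $E_d(x)E_d(-x)$ is $(E_d(x)-E_d(-x))x^d/d!$, which has the sign of $x$. Hence
\begin{equation}\label{eq:Epos}
E_d(x)E_d(-x)\ge1\quad\text{and}\quad E_d(x)>0\qquad(x\in\R,\ d\text{ even}).
\end{equation}

\begin{definition}
Let $d=2\lceil n^3\rceil$. For $0\le u\le v\le U$ put
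\[
Y_{u,v}=\sum_{u<\log p\le v}\ \sum_{1\le r\le n^3}\frac{\omega(p)^r}{rp^{r/2}},\qquad X_{u,v}=\Re Y_{u,v},
\]
\[
W_{u,v}=\frac{e^{\beta X_{u,v}}}{\bE e^{\beta X_{u,v}}},\qquad
\tW_{u,v}=\frac{E_d(\beta X_{u,v})}{\bE e^{\beta X_{u,v}}},\qquad \tZ=E_d(Y_U).
\]
A function is \emph{negligible} if its $L^q(\bP)$ norm is $O_q(e^{-cn^2})$ for each fixed $q$.
\end{definition}

We have $Y_{u,v}=\log Z_{u,v}+O(2^{-n^3/2})$ uniformly, so \eqref{eq:euler} applies to $e^{Y_{u,v}}$ as well. A negligible function stays negligible when it is multiplied by a function whose $L^q$ norms are $L^{O_q(1)}$.

\begin{lemma}\label{le:approx}
Let $0\le u\le v\le U$, $X=X_{u,v}$ and $Y=Y_{u,v}$.

{\rm(i)} For $a\in[-2,2]$, the polynomials $E_d(aX)$ and $E_d(Y)$ have height at most $e^{V/n}$ and differ negligibly from $e^{aX}$ and $e^Y$. They equal $(1+o(1))e^{aX}$ and $(1+o(1))e^Y$ where $|X|\le n^2$ and $|Y|\le n^2$, respectively.

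{\rm(ii)} Uniformly in $M>0$, the function $(1+W_{u,v}/M)^{-1}$ differs negligibly from a real polynomial in the same primes of height at most $e^{V/n}$.

{\rm(iii)} The set of $t$ with $\sup_{0\le x\le1}|Y(t+x)|>n^2$ has measure $O(e^{-n^2})$ with respect to $\Phi(t)dt$.
\end{lemma}

\begin{proof}
The heights of $X$ and $Y$ are at most $\exp(n^3U)$, and $n^9U=V/n$. By Hoeffding's inequality $\|Y\|_q\ll\sqrt{qn}$ for all $q\ge1$. Part (i) now follows from $|e^z-E_d(z)|\le e^{|z|}|z|^d/d!$ and \eqref{eq:euler}.

The function in (ii) is $\psi(X)$, where $\psi(x)=(1+ae^{\beta x})^{-1}$ for some $a>0$. This $\psi$ is analytic and bounded by $1$ in the strip $|\Im x|\le1/2$. By Bernstein's theorem on polynomial approximation of analytic functions, there is a real algebraic polynomial $\widetilde\psi$ of degree at most $r=\lfloor n^6\rfloor$ with $|\widetilde\psi-\psi|\le e^{-n^2/4}$ on $[-n^4,n^4]$. Outside that interval, Chebyshev's extremal inequality gives $|\widetilde\psi(x)|\le2(2|x|/n^4)^r$. So
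\[
\|\widetilde\psi(X)-\psi(X)\|_q\le e^{-n^2/4}+3\big\|(2X/n^4)^r\big\|_q\le e^{-n^2/4}+3(Cq/n)^{r/2}.
\]

For (iii), take $r=\lceil n^2\rceil$. The supremum of $|Y|^{2r}$ over $[t,t+1]$ is at most the integral of $|Y|^{2r}+2r|Y|^{2r-1}|Y'|$ over that interval. By Cauchy--Schwarz, \eqref{eq:mean} and $\|Y'\|_2\ll L$, its mean is $\ll Lr(Crn)^r$. Now apply Markov's inequality.
\end{proof}

The next lemma is the central estimate. It says that a polynomial whose spectrum is spread out has small averages against a subcritical chaos.

\begin{lemma}\label{le:average}
Let $1\le1/\delta\le u\le U$. Let $\Delta$ be a real polynomial in the primes with $\log p>u$, of height at most $T^{1/2}e^{-V}$. Suppose that $\|\Delta\|_2\le\sigma$, and that $\varsigma_\Delta(J)\le\sigma^2/u$ for every interval $J$ of length one. Then
\[
\E^*|A_\delta(\tW_u\Delta)|\ll\sigma(\delta u)^{-c}.
\]
\end{lemma}

\begin{proof}
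Put $v=1/\delta$, $M=(\delta u)^k$ and $\kappa=(1+W_{v,u}/M)^{-1}$. Let $\widetilde\kappa$ be the polynomial approximation to $\kappa$ from Lemma \ref{le:approx}. We split $\tW_u$ as $\tW_u(1-\widetilde\kappa)+\tW_u\widetilde\kappa$. All the polynomials whose means we take below have height at most $T$. Negligible errors can be absorbed in the claimed bound, because $\delta u\le e^n$.

Let $\eta=1-k$. Since $(1-\kappa)^2\le(W_{v,u}/M)^\eta$, independence and \eqref{eq:euler} give
\[
\bE\,W_u(1-\kappa)^2\le M^{-\eta}\,\bE W_{v,u}^{1+\eta}\ll(\delta u)^{-k\eta+k^2\eta(1+\eta)}=(\delta u)^{-k\eta^3}.
\]
By Cauchy--Schwarz and \eqref{eq:mean}, the first part therefore contributes at most
\[
\big(\bE\,\tW_u(1-\widetilde\kappa)^2\big)^{1/2}\big(\bE\,\tW_u\Delta^2\big)^{1/2}\ll\sigma(\delta u)^{-c}.
\]

For the second part let $F=A_\delta(\tW_u\widetilde\kappa\Delta)$. By \eqref{eq:Epos}, the polynomial $S=E_d(-\beta X_v)\,\bE e^{\beta X_v}$ satisfies $S\tW_v\ge1$. Hence
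\[
(\E^*|F|)^2\le\bE\tW_v\cdot\bE SF^2\ll\bE SF^2 .
\]
Write $F^2$ as a double integral over $x$ and $x'$. By independence the factor $\bE\Delta^x\Delta^{x'}$ splits off, and it is at most $\sigma^2$ in modulus. So we may replace $S,\tW_u,\widetilde\kappa$ by $W_v^{-1},W_u,\kappa$ at a cost $O(\sigma^2e^{-cn^2})$. Put $\Psi=W_{v,u}\kappa\Delta$ and $h(x)=\delta^{-1}W_v^x\mathbf 1_{[0,\delta]}(x)$. These depend on disjoint sets of primes, so what remains is
\[
\bE\Big[W_v^{-1}\Big|\int h(x)\Psi^x\,dx\Big|^2\Big]=\bE\Big[W_v^{-1}\int|\widehat h|^2\,d\varsigma_\Psi\Big],
\qquad \widehat h(\xi)=\int h(x)e^{-ix\xi}dx.
\]
The measure $\varsigma_\Psi$ is the convolution of the spectral measures of $W_{v,u}\kappa$ and of $\Delta$. The first of these has mass $\bE(W_{v,u}\kappa)^2\le M\,\bE W_{v,u}=M$. So $\varsigma_\Psi$ gives mass at most $M\sigma^2/u$ to each unit interval. Since $h$ is supported in $[0,1]$, the Sobolev inequality and Plancherel's theorem give
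\[
\sum_{m\in\Z}\ \sup_{[m,m+1]}|\widehat h|^2\ll\int\big(|\widehat h|^2+|\widehat h'|^2\big)\ll\int h^2 .
\]
Finally, $\bE[W_v^{-1}(W_v^x)^2]\ll1$ for $|x|\le1/v$, by \eqref{eq:euler}. The expression above is therefore $\ll M\sigma^2/(\delta u)=\sigma^2(\delta u)^{k-1}$, and $k<1$.
\end{proof}

The spectral hypothesis follows from the size of the coefficients alone. Let $\Omega(a)$ be the number of prime factors of $a$, counted with multiplicity.

\begin{definition}
Let $K\ge1$. A polynomial is \emph{$K$-bounded} if it can be written as
\[
\sum_{a,b\ge1}\frac{r(a,b)}{\sqrt{ab}}\,\omega(a/b)\qquad\text{with}\qquad|r(a,b)|\le K^{\Omega(ab)}.
\]
It is \emph{$K$-admissible} if, in addition, it is real, involves only primes with $U<\log p\le L$, and has height at most $T^{1/2}e^{-V}$.
\end{definition}

The product of a $K$-bounded and a $K'$-bounded polynomial is $(K+K')$-bounded.

\begin{lemma}\label{le:spread}
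Let $R$ be a $K$-bounded polynomial in the primes with $u<\log p\le v$, where $u\ge1$ and $e^u\ge2K^2$. Then there is $\sigma\ll_K(v/u)^{2K^2}$ such that $\|R\|_2\le\sigma$, and $\varsigma_{R-\bE R}(J)\le\sigma^2/u$ for every interval $J$ of length one.
\end{lemma}

\begin{proof}
Let $S=\prod_{u<\log p\le v}(1-K^2/p)^{-1}\ll_K(v/u)^{K^2}$. For coprime $a$ and $b$, summing over the common factor gives $|\widehat R(a/b)|^2\le S^2K^{2\Omega(ab)}/(ab)$. Thus $\|R\|_2^2\le S^4$. If $a/b\ne1$, then $a$ or $b$ has a prime factor $p$. Once the other factors are fixed, the condition $\log(a/b)\in J$ confines $\log p$ to an interval of length one. By Chebyshev's bound, the sum of $1/p$ over such primes with $\log p>u$ is $O(1/u)$. Hence $\varsigma_{R-\bE R}(J)\ll K^2S^4/u$.
\end{proof}

\begin{proposition}\label{pr:average}
Let $1\le1/\delta\le u\le U$, and let $R$ be $K$-admissible with $K$ fixed. Then
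\begin{align}
\E^*|A_\delta(\tW_U-\tW_u)|&\ll(\delta u)^{-c},\label{eq:av1}\\
\E^*\big|A_\delta\big(\tW_U(R-\bE R)\big)\big|&\ll_Kn^{40K^2}(\delta U)^{-c}.\label{eq:av2}
\end{align}
\end{proposition}

\begin{proof}
Lemmas \ref{le:average} and \ref{le:spread} give \eqref{eq:av2} at once. For \eqref{eq:av1}, let $v=\min(2u,U)$. Regard $z_p=\omega(p)/\sqrt p$ and $\bar z_p$ as formal variables. The coefficients of $\tW_{u,v}$ are then majorized by those of $\prod_p(1-z_p)^{-1}(1-\bar z_p)^{-1}$, so $\tW_{u,v}$ is $1$-bounded. The polynomial $\tW_v-\tW_u$ differs from $\tW_u(\tW_{u,v}-\bE\tW_{u,v})$ by a negligible polynomial of height at most $e^V$. The two lemmas thus give $\E^*|A_\delta(\tW_v-\tW_u)|\ll(\delta u)^{-c}$. Iterate and sum the geometric series.
\end{proof}

It remains to bring in the $\zeta$ function. Put
\[
\Lambda(t)=L^{-k^2}|\zeta(\tfrac12+it)|^\beta .
\]
Since $\zeta(\frac12+it)\ll T^{1/2}$ for $t\asymp T$, an interval of bounded length contributes only $O(T^{k-1})$ to $\nT{\Lambda}$. We shall ignore such endpoint effects. The following result is proved in Section \ref{se:sandwich}.

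\begin{proposition}\label{pr:sandwich}
For some $K=K(\beta)$ there are $K$-admissible polynomials $R^+\ge0$ and $R^-$, with $\bE R^+\le C$ and $\bE R^-\ge c$, such that as $T\to\infty$:

{\rm(i)} $\nT{(\Lambda-\tW_UR^+)_+}\to0$;

{\rm(ii)} $\nT{(A_\delta(\tW_UR^-)-A_\delta\Lambda)_+}\to0$ for every fixed $\delta\in(0,1]$.
\end{proposition}

\section{The chaos measure on unit intervals}\label{se:macro}

Choose $\gamma>20$ so large that the right side of \eqref{eq:av2} tends to zero for $\delta\ge n^\gamma/L$, with the $K$ of Proposition \ref{pr:sandwich}. Propositions \ref{pr:average} and \ref{pr:sandwich} give constants $0<c_\beta<C_\beta$ such that, for $1/\delta\le u\le U$,
\begin{align}
\nT{(A_\delta\Lambda-C_\beta A_\delta\tW_u)_+}&\ll(\delta u)^{-c}+o(1)&&\text{uniformly for }n^\gamma/L\le\delta\le1,\label{eq:upper}\\
\nT{(c_\beta A_\delta\tW_u-A_\delta\Lambda)_+}&\ll(\delta u)^{-c}+o(1)&&\text{for fixed }\delta\in(0,1].\label{eq:lower}
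\end{align}
For fixed $u$, the polynomial $\tW_u$ converges uniformly on $\T^\infty$ to the continuous function $|Z_u|^\beta/\bE|Z_u|^\beta$. Taking $\delta=1$ and $u$ a large constant, we recover in particular the known bounds
\begin{equation}\label{eq:moment}
\int_T^{2T}\Lambda(t)\,dt\asymp T .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $I=[a,a+\delta]\subset[0,1]$, so that $\lambda_{\beta,T}(I)=\delta A_\delta\Lambda(\tau+a)$. Fix $u\ge1/\delta$ and evaluate $\mu_{\beta,u}$ at $\omega=\theta_\tau$. By \eqref{eq:upper} and \eqref{eq:lower},
\begin{equation}\label{eq:both}
\limsup_{T\to\infty}\E\Big[\big(\lambda_{\beta,T}(I)-C_\beta\mu_{\beta,u}(I)\big)_++\big(c_\beta\mu_{\beta,u}(I)-\lambda_{\beta,T}(I)\big)_+\Big]\ll(\delta u)^{-c}.
\end{equation}
For each $u$ the variable $\mu_{\beta,u}[0,1]$ is bounded. So the case $I=[0,1]$ gives uniform integrability, and hence tightness.

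Let $(\omega,\lambda)$ be a limit point. Then $\omega$ has law $\bP$. By \eqref{eq:moment} we have $\E\lambda_{\beta,T}(J)\ll|J|$ for every interval $J$, so almost surely $\lambda$ does not charge the endpoints of $I$. Also $\mu_{\beta,u}(I)$ is a continuous function of $\omega$. By Fatou's lemma, the bound \eqref{eq:both} therefore holds for the pair $(\omega,\lambda)$. Let $u\to\infty$ and use Fatou's lemma again. We obtain
\[
c_\beta\mu_\beta(I)\le\lambda(I)\le C_\beta\mu_\beta(I)\qquad\text{almost surely}.
\]
This holds simultaneously for all intervals with rational endpoints, and hence for all Borel sets. The Radon--Nikodym theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:short}]
Take $\delta=1$ and $u=\log y$ in \eqref{eq:upper} and \eqref{eq:lower}. Then $A_1\Lambda(\tau)$ lies between $c_\beta A_1\tW_u(\tau)$ and $C_\beta A_1\tW_u(\tau)$, up to an error that tends to zero in probability. Using \eqref{eq:av1} to compare $u$ with a large constant, we see that $A_1\tW_u(\tau)$ converges in law to $\mu_\beta[0,1]$. This limit is almost surely positive, so the error can be absorbed. By Lemma \ref{le:approx} and \eqref{eq:euler}, $\tW_u\asymp u^{-k^2}|Z_u|^\beta$ on $[\tau,\tau+1]$ with probability $1-o(1)$. This proves the first estimate.

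For the second we may assume that $H$ is an integer. Fix $u$, and average \eqref{eq:upper} and \eqref{eq:lower} over $H$ consecutive unit intervals. By the Kronecker--Weyl theorem $A_H\tW_u\to1$ uniformly. Hence
\[
\limsup_{T\to\infty}\E\big[(A_H\Lambda(\tau)-C_\beta)_++(c_\beta-A_H\Lambda(\tau))_+\big]\ll u^{-c}.
\]
Now let $u\to\infty$.
\end{proof}

\begin{remark}\label{re:missing}
Theorem \ref{th:main} reduces the full conjecture to moments at one point and at two separated points. No uniformity is needed as the points merge. Suppose that for some $g>0$, all fixed polynomials $F\ge0$ and all disjoint closed intervals $I,J\subset[0,1]$, we have
\begin{align*}
\lim_{T\to\infty}\E[F(\theta_\tau)\lambda_{\beta,T}(I)]&=g\,\bE[F\mu_\beta(I)],\\
\limsup_{T\to\infty}\E[F(\theta_\tau)\lambda_{\beta,T}(I)\lambda_{\beta,T}(J)]&\le g^2\,\bE[F\mu_\beta(I)\mu_\beta(J)]<\infty.
\end{align*}
Then for any limit point, conditionally on $\omega$, the mean of $\lambda(I)$ is $g\mu_\beta(I)$ and the mean of $\lambda(I)\lambda(J)$ is at most $g^2\mu_\beta(I)\mu_\beta(J)$. By Theorem \ref{th:main}, $\lambda\otimes\lambda$ does not charge the diagonal, so the last inequality extends to $J=I$. The conditional variance of $\lambda(I)$ then vanishes, and $\lambda=g\mu_\beta$.
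\end{remark}

\section{The mesoscopic measure}\label{se:meso}

In this section we prove Theorem \ref{th:meso}. We first describe the limit law in a convenient way. Then we prove the convergence for the short Euler product, and finally we transfer it to $\zeta$.

For a centred Gaussian field $\Gamma$, either continuous or log-correlated, define $\Pi[\Gamma]$ as we defined $\Pi_\beta$, with $\Gamma$ in place of $G$. Suppose that $\Gamma$ is continuous, and let $\upsilon$ be an independent uniform point of $[0,1]$. By the Cameron--Martin formula, $\Pi[\Gamma]$ is the law of the probability measure proportional to
\begin{equation}\label{eq:rooted}
\exp\Big(\beta\Gamma(x)-\frac{\beta^2}2\,\mathcal V(x,\upsilon)\Big)dx,\qquad \mathcal V(x,y)=\Var(\Gamma(x)-\Gamma(y)).
\end{equation}
In particular it depends only on the law of the increments of $\Gamma$.

Let $\mathcal B$ be a complex Brownian motion with $\bE|\mathcal B_v|^2=v$. For $1\le S\le\infty$ put
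\[
\Gamma_S(x)=\Re\int_0^S\frac{e^{-ixv}-\mathbf 1_{v\le1}}{\sqrt v}\,d\mathcal B_v .
\]
For finite $S$ this field is smooth and has stationary increments.

\begin{lemma}\label{le:gauss}
We have $\Pi[\Gamma_S]\to\Pi_\beta$ as $S\to\infty$.
\end{lemma}

\begin{proof}
The covariance of $\Gamma_\infty$ is $\frac12\log(1/|x-y|)$ plus a smooth function. We use the existence and uniqueness of subcritical Gaussian chaos \cite{Kahane,Berestycki,Shamov}. For such a field and $\beta<2$, the normalized exponentials of its mollifications and of its martingale approximations converge in probability to the same measure, and their total masses converge in $L^1$. Hence $\Pi[\Gamma_S]\to\Pi[\Gamma_\infty]$. The fields $\Gamma_\infty$ and $G$ have the same law on test functions of mean zero supported in $(-1,2)$. So their mollifications have the same increments on $[0,1]$, in law. By \eqref{eq:rooted} and a passage to the limit, $\Pi[\Gamma_\infty]=\Pi[G]=\Pi_\beta$.
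\end{proof}

Let $j_0$ be the largest integer with $2^{j_0}\le L/n^\gamma$. Let $\rho$ and $\rho_u$ be the probability measures on $\R$ proportional to $\Lambda\mathbf 1_{[T,2T]}dt$ and $\tW_u\Phi\,dt$. The normalizing constant of the latter is $\bE\tW_u=1+o(1)$. Under a probability measure $Q$, let $s$ have law $\rho_U$, and let $\xi$ be an independent uniform point of $[0,1]$. Let $I_j$ be the interval of the grid $\xi+2^{-j}\Z$ that contains $s$. For a function $\Psi$ of intervals,
\begin{equation}\label{eq:grid}
\EQ\Psi(I_j)=2^j\int_\R\rho_U([t,t+2^{-j}])\,\Psi([t,t+2^{-j}])\,dt .
\end{equation}
We also need an elementary inequality. If $I'$ ranges over the $2^h$ equal subintervals of $I$, then for any two measures that charge $I$,
\begin{equation}\label{eq:wass}
\alpha(I)\dist(\alpha^I,\widetilde\alpha^I)\le2^{-h}\alpha(I)+2\sum_{I'}|\alpha(I')-\widetilde\alpha(I')| .
\end{equation}

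\begin{lemma}\label{le:twoscales}
Let $T\to\infty$, and let $j<j'\le j_0$ satisfy $j\to\infty$ and $j'-j\to\infty$. Then the law of $(\rho_U^{I_j},\rho_U^{I_{j'}})$ under $Q$ converges to $\Pi_\beta\otimes\Pi_\beta$.
\end{lemma}

\begin{proof}
Fix $h\ge1$ and put $S=4^h$, $\delta=2^{-j}$ and $u=S/\delta$. Then $u\le U$ for large $T$. Define $\delta'$ and $u'$ from $j'$ in the same way. The weight $\Phi$ is constant up to a factor $1+O(1/T)$ on unit intervals. So \eqref{eq:grid}, \eqref{eq:wass} and \eqref{eq:av1} give
\begin{equation}\label{eq:cut}
\EQ\dist(\rho_U^{I_j},\rho_u^{I_j})\ll2^{-h}+\E^*|A_{2^{-h}\delta}(\tW_U-\tW_u)|+o(1)\ll2^{-ch}+o(1),
\end{equation}
and likewise for $j'$. In view of \eqref{eq:cut} and Lemma \ref{le:gauss}, it is enough to show that the law of $(\rho_u^{I_j},\rho_{u'}^{I_{j'}})$ tends to $\Pi[\Gamma_S]\otimes\Pi[\Gamma_S]$.

Consider the process $\Xi_j(x)=X_u(s+\delta x)-X_u(s)$ on $[-1,1]$, and the corresponding process $\Xi_{j'}$. By \eqref{eq:mean} and Lemma \ref{le:approx}, any fixed joint moment of their values and derivatives can be computed, up to $o(1)$, by giving $\theta_s$ the law $W_U\,d\bP$. Under this law the $\omega(p)$ are independent, with densities $1+\beta p^{-1/2}\Re\omega(p)+O(1/p)$. The contribution of a prime $p$ to $\Xi_j(x)$ is
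\[
p^{-1/2}\Re\big(\omega(p)(p^{-i\delta x}-1)\big)+O(\delta p^{-1}\log p),
\]
where the error term has Haar mean zero. So its mean is
\[
\frac kp\big(\cos(\delta x\log p)-1\big)+O(\delta p^{-3/2}\log p).
\]
If $\log p\le u$, its covariance with the contribution of $p$ to $\Xi_{j'}(y)$ is
\[
\frac1{2p}\Re\big((p^{-i\delta x}-1)(p^{i\delta'y}-1)\big)+O(\delta\delta'p^{-3/2}\log^2p).
\]
The same formula holds when the two scales are equal. By Mertens' estimates, the mean and covariance of each of the two processes converge to those of
\begin{equation}\label{eq:limitprocess}
\Gamma_S(x)-\Gamma_S(0)-k\int_0^S\frac{1-\cos xv}v\,dv .
\end{equation}
The covariance between the two processes is $\ll\delta\delta'u^2=S^22^{j-j'}\to0$. Each summand is $O(\delta)$, so the cumulants of order at least three tend to zero. The same computation gives $\EQ|\Xi_j'(x)|^2+\EQ|\Xi_{j'}'(x)|^2\ll_S1$, which implies tightness. Thus $(\Xi_j,\Xi_{j'})$ converges in law, in the uniform topology, to two independent copies of \eqref{eq:limitprocess}.

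The relative position of $s$ in $I_j$ is $\upsilon_j=2^j(s-\xi)\bmod1$. The pair $(\upsilon_j,\upsilon_{j'})$ is independent of $s$, and it converges in law to a uniform point of $[0,1]^2$. We also have $\EQ X_u(s)^2\ll n^2$, so $|X_u|\le n^2$ on $I_j$ with probability $1-o(1)$. On that event, Lemma \ref{le:approx} shows that $\rho_u^{I_j}$ is proportional to $(1+o(1))\exp(\beta\Xi_j(x-\upsilon_j))dx$. The same holds for $j'$. The integral in \eqref{eq:limitprocess} equals $\Var(\Gamma_S(x)-\Gamma_S(0))$, and $\Gamma_S$ has stationary increments. So the two limits are independent copies of \eqref{eq:rooted} with $\Gamma=\Gamma_S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:meso}]
By the Arzel\`a--Ascoli theorem, finitely many test functions determine the distance between two laws to within any given accuracy. So we may fix one $1$-Lipschitz function $F$ on $\mathcal P$ with $|F|\le1$.

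The ratios $f_j=\rho(I_j)/\rho_U(I_j)$ form a martingale of mean one under $Q$, for the filtration $\sigma(\xi,I_j)$. By \eqref{eq:grid},
\begin{equation}\label{eq:represent}
\Pi_{\beta,T,j}(F)=\EQ\big[f_jF(\rho^{I_j})\big]+o(1)
\end{equation}
uniformly in $j$, the error coming from the endpoints of $[T,2T]$. Apply \eqref{eq:upper} with $\delta=2^{-j_0}$ and $u=U$. Together with \eqref{eq:moment} and \eqref{eq:grid}, it gives a constant $C_1$ such that $\EQ(f_{j_0}-C_1)_+\to0$. Let $g=\min(f_{j_0},C_1)$ and $g_j=\EQ[g\mid\xi,I_j]$. Then $\EQ|f_j-g_j|=o(1)$, uniformly for $j\le j_0$.

Fix $h$ with $2^{-h}\le\varepsilon$, and let $j\le j_0-h$. Using \eqref{eq:wass} with $\alpha=\rho$ and $\widetilde\alpha=f_j\rho_U$, we get
\[
\EQ\big[f_j\dist(\rho^{I_j},\rho_U^{I_j})\big]\le\varepsilon+2\,\EQ|f_{j+h}-f_j| .
\]
Put $F_j=F(\rho_U^{I_j})-\Pi_\beta(F)$, which is a function of $I_j$. Then \eqref{eq:represent} yields
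\begin{equation}\label{eq:twoterms}
|\Pi_{\beta,T,j}(F)-\Pi_\beta(F)|\le\varepsilon+2\,\EQ|g_{j+h}-g_j|+|\EQ\,gF_j|+o(1).
\end{equation}

Martingale increments are orthogonal, so $\sum_j\EQ|g_{j+h}-g_j|^2\le hC_1^2$. Hence $\EQ|g_{j+h}-g_j|>\varepsilon$ for at most $hC_1^2/\varepsilon^2$ values of $j$.

To treat the remaining term, let $\eta=\varepsilon^2/(2C_1^2)$. By Lemma \ref{le:twoscales} there is $r$ such that, for all large $T$, we have $|\EQ F_jF_{j'}|\le\eta$ whenever $r\le j\le j'-r$ and $j'\le j_0$. Suppose that $|\EQ\,gF_j|>\varepsilon$ for $N$ indices $j\ge r$ in one residue class modulo $r$. For a suitable choice of signs, Cauchy--Schwarz gives
\[
N\varepsilon\le\EQ\Big[g\sum\pm F_j\Big]\le C_1(4N+\eta N^2)^{1/2},
\]
so $N\le8C_1^2/\varepsilon^2$. Thus, outside a set of indices whose size is bounded independently of $T$, the right side of \eqref{eq:twoterms} is at most $4\varepsilon+o(1)$. Since $\varepsilon$ is arbitrary, this proves the theorem.
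\end{proof}

\section{Proof of Proposition \ref{pr:sandwich}: a majorant and a minorant for $|\zeta|^\beta$}\label{se:sandwich}

The approximate functional equation has length $T^{1/2}$, which is just too long to be admissible and leaves no room for a mollifier. We therefore cut it into pieces that accumulate at $T^{1/2}$, and we mollify each piece only as far as the remaining room allows. The contributions of the pieces turn out to decay geometrically.

A \emph{piece of width} $\ell\in[V,L]$ is a polynomial of height at most $T^{2/3}$ of the form
\[
D=\sum_{a\ge1}g\Big(\frac{\log a-v_0}\ell\Big)\frac{\omega(a)}{\sqrt a}.
\]
Here $v_0$ is real, and $g$ belongs to a fixed finite set of smooth compactly supported functions with $|g|\le1$. We write $g(x)=\int\widehat g(\xi)e^{i\xi x}d\xi$. The \emph{rough part} $B$ of $D$ is the same sum, restricted to the integers with no prime factor up to $e^U$. The usual bounds for divisor sums give $\|D\|_q+\|B\|_q\le L^{O_q(1)}$.

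Let $\cG=\{t:|Y_U(t)|\le n^2\}$. By Lemma \ref{le:approx} and \eqref{eq:euler},
\begin{equation}\label{eq:good}
\nT{\mathbf 1_{\cG^c}}\ll e^{-n^2},\qquad\text{and}\qquad|\tZ|^\beta\asymp U^{k^2}\tW_U\quad\text{on }\cG .
\end{equation}
We shall use twice the inequality
\begin{equation}\label{eq:young}
|z|^\beta\le|z|^2e^{(\beta-2)x}+e^{\beta x}\qquad(z\in\mathbb C,\ x\in\R),
\end{equation}
which follows by comparing $|z|$ with $e^x$. The first step is to factor out the small primes.

\begin{lemma}\label{le:factor}
For every piece, $\nT{\mathbf 1_\cG|D-\tZ B|^\beta}\ll U^{k^2}$.
\end{lemma}

\begin{proof}
On $\cG$, inequality \eqref{eq:young} gives
\[
|D-\tZ B|^\beta\ll|D-\tZ B|^2E_d((\beta-2)X_U)+E_d(\beta X_U).
\]
The right side is a non-negative polynomial of height at most $T$. By \eqref{eq:mean}, \eqref{eq:euler} and Lemma \ref{le:approx}, it suffices to prove that $\bE|D-Z_UB|^2|Z_U|^{\beta-2}\ll U^{k^2}$. We have
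\[
D-Z_UB=\sum_b\frac{\omega(b)}{\sqrt b}\int\widehat g(\xi)e^{i\xi(\log b-v_0)/\ell}\big(Z_U[-i\xi/\ell]-Z_U[0]\big)d\xi,
\]
where $b\le T$ has no prime factor up to $e^U$. By \eqref{eq:euler}, the $L^2$-valued analytic function $z\mapsto|Z_U|^{k-1}Z_U[z]$ has norm $\ll U^{k^2/2}(2+U|z|)^C$ for $|\Re z|\le1/U$. Cauchy's estimate for its derivative gives
\[
\big\||Z_U|^{k-1}(Z_U[-i\xi/\ell]-Z_U[0])\big\|_2\ll U^{k^2/2}\,\frac U\ell\,(2+|\xi|)^{C}.
\]
Now use the orthogonality of the $\omega(b)$, Minkowski's inequality and $\sum_b1/b\ll L/U$. The expectation is $\ll U^{k^2}LU/\ell^2$, and $\ell^2\ge V^2=LU$.
\end{proof}

Next we construct the mollifiers attached to a width $\ell$. For $m\ge3$ with $\ell e^{-m}>U$, let
\[
P_m=\Re\sum_{\max(U,\ell e^{-m-1})<\log p\le\ell e^{-m}}\frac{\omega(p)}{\sqrt p},
\qquad\text{and put}\qquad P=\sum_mP_m\mathbf 1_{|P_m|\le m/10}.
\]
For $\alpha\in[-2,2]$ define
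\[
e_m(\alpha)=E_{2m}(\alpha P_m)+(10P_m/m)^{2m},\qquad N_\alpha=\prod_me_m(\alpha).
\]
If $|P_m|\le m/10$, then Taylor's formula gives $e_m(\alpha)\ge(1-e^{-m})e^{\alpha P_m}$. Otherwise $e_m(\alpha)\ge1$, by \eqref{eq:Epos}. Hence, everywhere on $\T^\infty$,
\begin{equation}\label{eq:N}
N_\alpha\ge\tfrac12e^{\alpha P}.
\end{equation}
Since $\sum_{m\ge3}2me^{-m}<1$, the height of $N_\alpha$ is at most $e^\ell$. The coefficients of $e_m(\alpha)$ are majorized by those of $\exp(22P_m)$, so $N_\alpha$ is $11$-bounded.

\begin{lemma}\label{le:mollified}
Let $B$ be the rough part of a piece of width $\ell$. Let $q\in\{0,1,2\}$ and $N=N_{\alpha_1}\cdots N_{\alpha_h}$, where $h$ is fixed and $2q+\alpha_1+\dots+\alpha_h=\beta$. If $q=2$, assume also that $\ell\gg L$. Then
\[
\bE\,|B|^{2q}N\ll(\ell/U)^{k^2}.
\]
\end{lemma}

\begin{proof}
Put $w=\ell e^{-3}$. We first show that
\begin{equation}\label{eq:ZN}
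\bE\,|Z_{U,w}[z]|^{2q}N\ll(\ell/U)^{k^2}(2+\ell|z|)^C\qquad(|\Re z|\le1/\ell).
\end{equation}
The expectation is a product over the blocks of primes. In each block $\sum1/p\ll1$, so $\|P_m\|_r\ll\sqrt r$ for all $r\ge1$. It follows that $\|e_m(\alpha)-e^{\alpha P_m}\|_r\ll_re^{-m}$. Replacing every $e_m(\alpha_i)$ by $e^{\alpha_iP_m}$ therefore changes the $m$th factor by $O(e^{-m})$. After the replacement that factor is at least $1$, by Jensen's inequality. So the original product is bounded by a constant times the new one, which is evaluated as in \eqref{eq:euler}. This proves \eqref{eq:ZN}, and with it the case $q=0$.

Now let $q\ge1$. Write $B=\sum_bF_b\,\omega(b)/\sqrt b$, where $b$ has no prime factor up to $e^w$, and $F_b$ depends on the primes with $U<\log p\le w$. With $g_1(x)=e^{-x}g(x)$, we have
\[
F_b=\int\widehat g_1(\xi)\,e^{(1+i\xi)(\log b-v_0)/\ell}\,Z_{U,w}[-(1+i\xi)/\ell]\,d\xi .
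\]
So \eqref{eq:ZN} and Minkowski's inequality give
\[
\big(\bE|F_b|^{2q}N\big)^{1/q}\ll e^{2(\log b-v_0)/\ell}(\ell/U)^{k^2/q}.
\]
Moreover $F_b=0$ unless $b\le T$ and $\log b\le v_0+O(\ell)$. By the upper bound sieve, the number of integers up to $x$ with no prime factor up to $e^w$ is $O(x/w)$ for $x\ge e^w$. So the sum of $1/b$ is bounded over any range of length $\ell$ for $\log b$. Summing a geometric series, we get
\[
\sum_b\frac1b\big(\bE|F_b|^{2q}N\big)^{1/q}\ll(\ell/U)^{k^2/q}.
\]
For $q=1$ the left side equals $\bE|B|^2N$, by orthogonality. For $q=2$, each $b$ has at most $L/w=O(1)$ prime factors. Conditionally on the primes up to $e^w$, the mean of $|B|^4$ is therefore $\ll(\sum_b|F_b|^2/b)^2$. Another use of Minkowski's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:sandwich}(i)]
The Hardy--Littlewood approximate functional equation \cite[Chapter 4]{Titchmarsh} states that, for $x,y\ge1$ with $2\pi xy=t$,
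\[
\zeta(\tfrac12+it)=\sum_{a\le x}a^{-1/2-it}+\chi(\tfrac12+it)\sum_{a\le y}a^{-1/2+it}+O(x^{-1/2}+y^{-1/2}),
\]
where $|\chi(\frac12+it)|=1$. Put $\ell_i=2^{-i}L/10$, and let $i_0\asymp\log n$ be the largest index with $\ell_{i_0}\ge V$. Fix a smooth non-increasing function $\phi$ that equals $1$ on $(-\infty,-1]$ and $0$ on $[1,\infty)$, with $\phi'$ even. Take $x=\sqrt{t/2\pi}\,\exp(v\ell_{i_0})$ and average against $-\phi'(v)dv$. For $t\in[T/2,4T]$ we obtain
\[
|\zeta(\tfrac12+it)|\le2\sup_{-2\le r\le0}|D^{(r)}(t)|+O(1),\qquad
D^{(r)}=\sum_a\phi\Big(\frac{\log a-L/2-r}{\ell_{i_0}}\Big)\frac{\omega(a)}{\sqrt a}.
\]
By \eqref{eq:mean}, $\E^*|\partial_rD^{(r)}|^2\ll1/\ell_{i_0}$. So the supremum may be replaced by $|D^{(0)}(t)|$, with an error of bounded mean square.

Write $D^{(0)}=D_0+\dots+D_{i_0+1}$, where for each $i\le i_0$
\[
D_0+\dots+D_i=\sum_a\phi\Big(\frac{\log a-L/2}{\ell_i}+3\Big)\frac{\omega(a)}{\sqrt a}.
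\]
For $i\le i_0$, the polynomial $D_i$ is a piece of width $\ell_i$ with $v_0=L/2$, and its height is at most $T^{1/2}e^{-2\ell_i}$. Indeed, for $i\ge1$ we have $g(x)=\phi(x+3)-\phi(x/2+3)$. For $i=0$ we take $\phi(x+3)$ and cut it off smoothly to the left of $-5$. The last term $D_{i_0+1}$ is a piece of width $\ell_{i_0}$, with $g(x)=\phi(x)-\phi(x+3)$.

Let $B_i$ be the rough part of $D_i$. Using the mollifiers attached to the width of $D_i$, put
\[
R_i=C(i+1)^4(U/L)^{k^2}\big(|B_i|^2N_{\beta-2}+N_\beta\big).
\]
By \eqref{eq:young} and \eqref{eq:N}, the last bracket is at least $\frac12|B_i|^\beta$. We also have $(\sum_ix_i)^\beta\ll\sum_i(i+1)^4x_i^\beta$ for $x_i\ge0$. If $C$ is large enough, Lemma \ref{le:factor} and \eqref{eq:good} therefore give
\[
\Big\|\mathbf 1_\cG\Big(\Lambda-\tW_U\sum_{i\le i_0+1}R_i\Big)_+\Big\|_{(T)}\ll i_0^5(U/L)^{k^2}\to0 .
\]
Moreover $\nT{\mathbf 1_{\cG^c}\Lambda}\to0$, by H\"older's inequality, \eqref{eq:good} and the second moment of $\zeta$.

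By Lemma \ref{le:mollified}, $\bE R_i\ll(i+1)^42^{-ik^2}$. The polynomial $\tW_UR_{i_0+1}$ is non-negative and has height at most $T$, so $\nT{\tW_UR_{i_0+1}}\ll\bE R_{i_0+1}\to0$. We may thus take $R^+=\sum_{i\le i_0}R_i$. Its mean is bounded. The height of $R_i$ is at most $T^{1/2}e^{-\ell_i}\le T^{1/2}e^{-V}$. Since $i_0^5(U/L)^{k^2}\to0$, the polynomial $R^+$ is $12$-bounded for large $T$, and so it is admissible.
\end{proof}

Note that part (i) and \eqref{eq:mean} imply $\nT{\Lambda}\ll1$.

\begin{proof}[Proof of Proposition \ref{pr:sandwich}(ii)]
Put $r=(2-k)/(1-k)$, $h=\lceil r\rceil$ and $\ell=L/(10(h+3))$. Let $D$ be the piece of width $\ell$ with $v_0=0$, where $g$ is supported in $[-2,2]$ and equals $1$ on $[-1,1]$. Let $B$ be its rough part, and let $N=N_{\beta-2}$. We first find a polynomial below $|B|^\beta$, and then compare $D$ with $\zeta$.

Weissler's inequality \cite{Weissler} states that
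\[
\sum_m|a_m|^2k^m\le\Big\|\sum_m a_mz^m\Big\|_{L^\beta(\T)}^2
\]
for analytic polynomials on the circle. By Minkowski's inequality it extends to several variables, with $k$ raised to the total degree; compare \cite{BBSSZ}. Hence
\[
\|B\|_\beta^2\ge\sum_{b\le e^\ell}\frac{k^{\Omega(b)}}b\gg(L/U)^k,
\]
where $b$ has no prime factor up to $e^U$. To see the last bound, consider all integers $b$ composed of primes with $U<\log p\le\ell/4$, with weights $k^{\Omega(b)}/b$. Their total weight is $\asymp(L/U)^k$, and the weighted mean of $\log b$ is at most $\ell/2$. So at least half of the weight lies on $b\le e^\ell$.

By \eqref{eq:N} and H\"older's inequality, $\bE|B|^\beta\le2(\bE|B|^2N)^k(\bE N_\beta)^{1-k}$. With Lemma \ref{le:mollified}, this gives
\begin{equation}\label{eq:secondlower}
\bE\,|B|^2N\gg(L/U)^{k^2}.
\end{equation}
Let $\alpha=(r-h)(\beta-2)\in[0,2]$. Two uses of \eqref{eq:N} give $N^r\le2N^he^{\alpha P}\le4N^hN_\alpha$. For $0<\varepsilon<1$, apply the inequality $x^k\ge x-x^2$ with $x=\varepsilon|B|^2N^{1/(1-k)}$, and divide by $N^{k/(1-k)}$. We obtain
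\[
|B|^\beta\ge R:=\varepsilon|B|^2N-4\varepsilon^2|B|^4N^hN_\alpha .
\]
Since $4+h(\beta-2)+\alpha=\beta$, Lemma \ref{le:mollified} applies to the second term. By \eqref{eq:secondlower}, we can fix $\varepsilon$ so small that $\bE R\gg(L/U)^{k^2}$. The height of $R$ is at most $e^{(h+5)\ell}\le T^{1/5}$. So $R_0=(U/L)^{k^2}R$ is $K$-admissible for some $K=K(\beta)$, and $\bE R_0\gg1$. Lemma \ref{le:factor} and \eqref{eq:good} now give
\begin{equation}\label{eq:minor}
\nT{(\tW_UR_0-CL^{-k^2}|D|^\beta)_+}\to0 .
\end{equation}
Here the set $\cG^c$ is handled by Cauchy--Schwarz, since $\E^*(\tW_UR_0)^2\le L^{O(1)}$.

Let $\mathcal D(t)=\sum_{a\le T}a^{-1/2-it}$. By \cite[Theorem 4.11]{Titchmarsh}, $\mathcal D(t)=\zeta(\frac12+it)+O(T^{-1/2})$ for $t\in[T/3,5T]$. Also
\[
D(t)=\int\widehat g(\xi)\,\mathcal D(t-\xi/\ell)\,d\xi .
\]
As a function of $\xi$, the integrand is a Schwartz function whose spectrum lies in a fixed compact set, because $L/\ell$ is constant. For $\beta\le1$, the Plancherel--P\'olya--Nikolskii inequality \cite[Section 1.3.2]{Triebel} bounds the $L^1(\R)$ norm of such a function by a constant times its $L^\beta(\R)$ quasi-norm. For $\beta>1$ we use Jensen's inequality instead. In both cases,
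\[
|D(t)|^\beta\ll\int\frac{|\mathcal D(t-\xi/\ell)|^\beta}{(1+|\xi|)^3}\,d\xi .
\]
Apply $L^{-k^2}A_\delta$ to both sides. By \eqref{eq:mean}, every translate of $\mathcal D$ has mean square $O(L)$. So the range $|\xi|>L^{3/4}$ contributes $O(L^{k-3/2})$ in the norm $\|\cdot\|_{(T)}$. In the remaining range we may bound $L^{-k^2}|\mathcal D|^\beta$ by $C\Lambda+o(1)$. There the shift $\xi/\ell$ is $O(L^{-1/4})$. Since $\nT{\Lambda}\ll1$, such a shift changes $A_\delta\Lambda$ by $O(\delta^{-1}L^{-1/4})$ in norm. Hence, for fixed $\delta$,
\[
\nT{(L^{-k^2}A_\delta|D|^\beta-CA_\delta\Lambda)_+}\to0,
\]
with $C$ independent of $\delta$. Together with \eqref{eq:minor}, this proves (ii) with $R^-=cR_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} L.-P. Arguin and E. Bailey, Large deviation estimates of Selberg's central limit theorem and applications, \emph{Int. Math. Res. Not.} (2023).

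\bibitem{ABR} L.-P. Arguin, P. Bourgade and M. Radziwi\l\l, The Fyodorov--Hiary--Keating conjecture I, II, arXiv:2007.00988 and arXiv:2307.00982.

\bibitem{AC} L.-P. Arguin and N. Creighton, Lower bounds for the large deviations and moments of the Riemann zeta function on the critical line, arXiv:2603.01711.

\bibitem{AOR} L.-P. Arguin, F. Ouimet and M. Radziwi\l\l, Moments of the Riemann zeta function on short intervals of the critical line, \emph{Ann. Probab.} 49 (2021).

\bibitem{Atherfold} C. Atherfold, The $\beta=2$ partition function of Dirichlet $L$-functions and typical maxima, arXiv:2608.09906.

\bibitem{Berestycki} N. Berestycki, An elementary approach to Gaussian multiplicative chaos, \emph{Electron. Commun. Probab.} 22 (2017).

\bibitem{BBSSZ} A. Bondarenko, O. F. Brevig, E. Saksman, K. Seip and J. Zhao, Pseudomoments of the Riemann zeta function, \emph{Bull. Lond. Math. Soc.} 50 (2018).

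\bibitem{Furstenberg} H. Furstenberg, Ergodic fractal measures and dimension conservation, \emph{Ergodic Theory Dynam. Systems} 28 (2008).

\bibitem{FHK} Y. V. Fyodorov, G. A. Hiary and J. P. Keating, Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function, \emph{Phys. Rev. Lett.} 108 (2012).

\bibitem{FK} Y. V. Fyodorov and J. P. Keating, Freezing transitions and extreme values: random matrix theory, $\zeta(1/2+it)$ and disordered landscapes, \emph{Philos. Trans. R. Soc. A} 372 (2014).

\bibitem{Harper13} A. J. Harper, Sharp conditional bounds for moments of the Riemann zeta function, arXiv:1305.4618.

\bibitem{Harper19} A. J. Harper, On the partition function of the Riemann zeta function, and the Fyodorov--Hiary--Keating conjecture, arXiv:1906.05783.

\bibitem{HRS} W. Heap, M. Radziwi\l\l\ and K. Soundararajan, Sharp upper bounds for fractional moments of the Riemann zeta function, \emph{Q. J. Math.} 70 (2019).

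\bibitem{HS} W. Heap and K. Soundararajan, Lower bounds for moments of zeta and $L$-functions revisited, \emph{Mathematika} 68 (2022).

\bibitem{Kahane} J.-P. Kahane, Sur le chaos multiplicatif, \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).

\bibitem{NSW} M. Nikula, E. Saksman and C. Webb, Multiplicative chaos and the characteristic polynomial of the CUE: the $L^1$-phase, \emph{Trans. Amer. Math. Soc.} 373 (2020).

\bibitem{RS} M. Radziwi\l\l\ and K. Soundararajan, Moments and distribution of central $L$-values of quadratic twists of elliptic curves, \emph{Invent. Math.} 202 (2015).

\bibitem{SW16} E. Saksman and C. Webb, Multiplicative chaos measures for a random model of the Riemann zeta function, arXiv:1604.08378.

\bibitem{SW20} E. Saksman and C. Webb, The Riemann zeta function and Gaussian multiplicative chaos: statistics on the critical line, \emph{Ann. Probab.} 48 (2020).

\bibitem{Shamov} A. Shamov, On Gaussian multiplicative chaos, \emph{J. Funct. Anal.} 270 (2016).

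\bibitem{Tao} T. Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, \emph{Forum Math. Pi} 4 (2016).

\bibitem{Titchmarsh} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.

\bibitem{Triebel} H. Triebel, \emph{Theory of Function Spaces}, Birkh\"auser, 1983.

\bibitem{Vihko} S. Vihko, Dirichlet $L$-functions on the critical line and multiplicative chaos, arXiv:2506.16115.

\bibitem{Webb} C. Webb, The characteristic polynomial of a random unitary matrix and Gaussian multiplicative chaos: the $L^2$-phase, \emph{Electron. J. Probab.} 20 (2015).

\bibitem{Weissler} F. B. Weissler, Logarithmic Sobolev inequalities and hypercontractive estimates on the circle, \emph{J. Funct. Anal.} 37 (1980).

\end{thebibliography}

\end{document}
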